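\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,amsfonts}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\w}[1]{\widetilde{#1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[The Bound $n/2$ in the Converse Theorem]
{The Bound $n/2$ in the Converse Theorem for General Linear Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over any global function field and for $n\ge 2m+3$, we construct tempered representations of $\GL(n)$ which are not nearly equivalent to any automorphic representation, although almost all of their twists by cusp forms of rank at most $m$ have entire $L$-functions with the correct functional equations. The proportion of exceptional twists decays like a power of the conductor. For odd $n$ this reaches every rank below the bound $[n/2]$ in Jacquet's conjecture.
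\end{abstract}

\maketitle

\section{Introduction}\label{intro}

In this article we study how large the twists in the converse theorem for $\GL(n)$ have to be. Jacquet conjectured that cuspidal twists of rank at most $[n/2]$ are enough. We prove, over global function fields, that twists of rank less than $[(n-1)/2]$ are not enough if a set of twists of density zero is disregarded.

Our main result constructs, for $n\ge 2m+3$, a representation of $\GL(n)$ over the ad\`eles which is tempered everywhere, which differs from every automorphic representation at infinitely many places, and which satisfies the hypotheses of the converse theorem for almost all twists of rank at most $m$ (cf.\ Corollary \ref{rank}). Among the twists of a given rank whose conductor has norm $N$, the proportion of exceptions is at most $N^{-1/60}$. In ranks less than $n/4-1$ there are no exceptions.

The construction uses only the size of the family of twists. It applies to any family, in ranks less than $n$, which has $O(N^{\gamma})$ members with conductor of norm at most $N$ for some $\gamma<n/2$ (cf.\ Theorem \ref{main}). This also gives results for twists with restricted ramification and for twists by characters (cf.\ Corollaries \ref{restricted} and \ref{characters}).

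Let us recall the setting. Let $k$ be a global field with ring of ad\`eles $\A$. Let $\Pi=\otimes_v\Pi_v$ be an irreducible, admissible representation of $\GL(n,\A)$ whose central character is trivial on $k^\times$ and whose Euler product converges in a right half plane. For a cuspidal representation $\tau$ of $\GL(j,\A)$, one calls $L(s,\Pi\times\tau)$ \emph{nice} if it and $L(s,\w\Pi\times\w\tau)$ are entire, are bounded in vertical strips, and satisfy
\begin{equation}\label{fe}
L(s,\Pi\times\tau)=\epsilon(s,\Pi\times\tau)\,L(1-s,\w\Pi\times\w\tau).
\end{equation}
One calls $\Pi$ \emph{quasi-automorphic} if there is an automorphic representation $\Pi'$ with $\Pi_v\cong\Pi'_v$ for almost all $v$.

Cogdell and Piatetski-Shapiro proved that $\Pi$ is cuspidal automorphic if all its twists of rank at most $n-1$ are nice \cite{cps1}, and then lowered $n-1$ to $n-2$ for $n\ge3$ \cite{cps2}. Versions with restricted ramification are in \cite{cps1,bk}. Two conjectures are formulated in \cite[\S 8]{cps2}. The first, due to Jacquet, is that $n-2$ may be replaced by $[n/2]$. Its local counterpart was proved by Chai \cite{chai} and by Jacquet and Liu \cite{jl}, and the sharpness of the local bound is studied in \cite{alst}.

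In the negative direction, Piatetski-Shapiro showed that twists by characters do not imply automorphy when $n\ge4$; we refer to \cite{cogdell} for an account. His examples come from changing finitely many local components of an automorphic representation, so they are quasi-automorphic. The second conjecture of \cite[\S 8]{cps2} predicts that this is the only obstruction: twists by characters should imply quasi-automorphy for every $n$. Since quasi-automorphy is all that a weak functorial transfer requires, the number of twists needed for it is the question that matters in applications. Local examples give no information about this question, and it is the one we address.

We now describe the method. Let $k$ be a function field with field of constants $\F_q$. If the conductor of $\tau$ has degree $Q$, then $L(s,\Pi\times\tau)$ is nice exactly when it is a polynomial in $q^{-s}$, of a prescribed degree $D=nQ+O(1)$, whose second half is the reflection of its first half. The first half involves only the places of degree less than $D/2$. Each degree $d\ge D/2$ then imposes one linear equation on the traces of the Satake parameters of $\Pi$ at the places of degree $d$. There are at most $q^{(m+1+o(1))Q}$ twists of rank at most $m$ with conductor of degree $Q$. In degree $d$ we therefore have about $q^d/d$ unknowns and at most
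\begin{equation}\label{heur}
q^{(2(m+1)/n+o(1))d}
\end{equation}
equations. For $n\ge2m+3$ there are far fewer equations than unknowns, and we choose the local components by induction on $d$. Euler products with prescribed analytic behavior have been built one block of primes at a time in other contexts, for instance in \cite{seip}.

Two things have to be proved. The equations must be solvable, and the solution must have little effect on the twists of larger conductor, since these supply the right hand sides of later equations. As in the large sieve of Duke and Kowalski \cite{dk}, our information comes from Rankin-Selberg $L$-functions: by the Riemann hypothesis, two different equations have inner product about $q^{-d/2}$ at most. This settles both points when there are fewer than $q^{d/2}$ equations, which is the range $m<n/4-1$. With more equations, such a bound does not even imply linear independence.

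We pass from $n/4$ to $n/2$ by giving up a small random set of equations (cf.\ Proposition \ref{key}). The right hand sides of these equations are replaced by large values, chosen so that every right hand side has mean zero. The interaction between the equations then has square root cancellation. The idea of discarding some vectors to make a Gram matrix invertible goes back to Bourgain and Tzafriri \cite{bt}, and our repeated correction with fresh random samples is similar to the ``golfing scheme'' of Gross \cite{gross}. The additional point here is that the solution has to be small against infinitely many other vectors at once.

We should state clearly what is not proved. We do not remove the exceptional twists in ranks $n/4-1$ and above, so the sharpness of Jacquet's bound is obtained for almost all twists and not for all twists. We prove no converse theorem, with or without exceptions, in rank $[n/2]$. For even $n$ the family of all twists of rank $n/2-1$ is not covered, since the main exponent in (\ref{heur}) is then equal to one. Finally, we use Lafforgue's theorem throughout and do not treat number fields.

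\tableofcontents

\section{The Preliminaries}\label{pre-sec}

From now on $k$ is the function field of a smooth, projective, geometrically connected curve of genus $g$ over $\F_q$, and $n\ge3$ is an integer. We put $q_v=q^{\deg v}$ and
\[ u=q^{1/2-s}. \]
In this section the implied constants depend only on $k$ and $n$, unless we say otherwise.

For $1\le j\le n$ fix a set $\cA_j$ of unitary representatives for the cuspidal representations of $\GL(j,\A)$ modulo twists by complex powers of $|\det|$. Such a twist only shifts the variable $s$, so it does not affect whether an $L$-function is nice. For $\tau\in\cA_j$ let $Q(\tau)$ be the degree of its conductor. Let $e(\tau)$ be the order of the group
\[ \left\{q^{-it} : t\in\mathbb R,\ \tau\otimes|\det|^{it}\cong\tau\right\}. \]
Comparing central characters shows that this is a group of $j$-th roots of unity.

\subsection{$L$-functions of Pairs}

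Let $\pi_v$ and $\pi'_v$ be irreducible, tempered representations of $\GL(r,k_v)$ and $\GL(r',k_v)$. By \cite{jpss} we have
\[ L(s,\pi_v\times\pi'_v)=\prod_{\beta}\left(1-\beta q_v^{-s}\right)^{-1}, \]
with at most $rr'$ numbers $\beta$, all satisfying $|\beta|\le1$. Let $\lambda_\pi(v)$ be the coefficient of $q_v^{-s}$ in $L(s,\pi_v)$, so that $|\lambda_\pi(v)|\le r$. If $\pi_v$ is unramified, then multiplicativity of the local factors gives $\sum\beta=\lambda_\pi(v)\lambda_{\pi'}(v)$.

Let $\pi$ and $\pi'$ be irreducible, admissible representations of the ad\`elic groups, of ranks at most $n$, which are tempered at every place. Then
\begin{equation}\label{log}
\log L(s,\pi\times\pi')=\sum_{d\ge1}p_d\,\frac{u^d}{d},\qquad
p_d=q^{-d/2}\sum_{\deg v\,\mid\, d}\deg v\sum_\beta\beta^{d/\deg v}.
\end{equation}
We have $\sum_{\deg v\le x}\deg v\ll q^x$. Hence $p_d\ll q^{d/2}$, and the places of degree less than $d$ contribute $O(1)$ to $p_d$.

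Suppose that both central characters are trivial on $k^\times$, and let $a(\pi_v\times\pi'_v)$ denote the exponent of the local conductor. Then
\begin{equation}\label{eps}
\epsilon(s,\pi\times\pi')=w\,u^{D},\qquad
D=D(\pi\times\pi')=rr'(2g-2)+\sum_v a(\pi_v\times\pi'_v)\deg v,
\end{equation}
with $|w|=1$.

We will use the following results from \cite[Th\'eor\`eme VI.10 and Appendice B]{lafforgue}. The assertion about the zeros rests on \cite{deligne}.

\begin{thm}[Lafforgue]\label{laf}
Let $\pi$ and $\pi'$ be unitary, cuspidal representations of general linear groups over $\A$. Their local components are tempered. The function $L(s,\pi\times\pi')$ is rational in $u$, it satisfies the functional equation, and its zeros lie on $|u|=1$. Moreover:
\begin{itemize}
\item[(a)] If $\pi'$ is not a twist of $\w\pi$ by a power of $|\det|$, then it is a polynomial of degree $D(\pi\times\pi')$.
\item[(b)] If $\pi'=\w\pi$ and $e=e(\pi)$, then it is a polynomial of degree $D(\pi\times\pi')+2e$, with all its zeros on $|u|=1$, divided by $(1-q^{e/2}u^e)(1-q^{-e/2}u^e)$.
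\end{itemize}
\end{thm}

\begin{lem}\label{cond}
Let $\tau,\tau'\in\cA_1\cup\dots\cup\cA_n$.
\begin{itemize}
\item[(a)] We have $D(\tau\times\w\tau')\ll1+Q(\tau)+Q(\tau')$.
\item[(b)] If $\Pi^0$ is a unitary, cuspidal representation of $\GL(n,\A)$, then $D(\Pi^0\times\tau)=nQ(\tau)+O(1)$, where the implied constant depends also on $\Pi^0$.
\end{itemize}
\end{lem}

\begin{proof}
By the local Langlands correspondence \cite{lrs}, the local exponents are Artin conductors of Weil-Deligne representations. The Artin conductor exceeds the Swan conductor by at most the dimension, and the Swan conductor is the sum of the breaks, counted with multiplicity. The tensor product of a representation with the single break $x$ and one with the single break $y$ has all its breaks at most $\max(x,y)$, with equality if $x\ne y$ \cite[Chapter 1]{katz}. It follows that $a(\tau_v\times\w\tau'_v)\ll a(\tau_v)+a(\tau'_v)$, both sides being zero when $\tau_v$ and $\tau'_v$ are unramified. This is part (a).

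If $\Pi^0_v$ is unramified, then $a(\Pi^0_v\times\tau_v)=n\,a(\tau_v)$. At each of the finitely many other places let $x$ be the largest break of $\Pi^0_v$. A break $y>x$ of $\tau_v$ contributes $ny$ to the Swan conductor of the product, and a break $y\le x$ contributes between $0$ and $nx$. Hence $a(\Pi^0_v\times\tau_v)=n\,a(\tau_v)+O(1)$. This is part (b).
\end{proof}

\subsection{Almost Orthogonality}

Let $H_d$ be the space of complex functions on the set of places of degree $d$, with the inner product
\begin{equation}\label{inner}
\ip{b}{b'}=\frac{d}{q^d}\sum_{\deg v=d}b(v)\overline{b'(v)}.
\end{equation}
We regard $\lambda_\tau$ as an element of $H_d$. Its norm is $O(1)$.

\begin{lem}\label{orth}
Let $\tau,\tau'\in\cA_1\cup\dots\cup\cA_n$. In $H_d$ we have
\[ \ip{\lambda_\tau}{\lambda_{\tau'}}=M+O\left((1+Q(\tau)+Q(\tau'))\,q^{-d/2}\right), \]
where $M=e(\tau)$ if $\tau=\tau'$ and $e(\tau)$ divides $d$, and $M=0$ otherwise.
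\end{lem}

\begin{proof}
Apply (\ref{log}) to $\tau\times\w\tau'$. By Theorem \ref{laf} and Lemma \ref{cond}(a),
\[ p_d=Mq^{d/2}+O(1+Q(\tau)+Q(\tau')). \]
On the other hand, $\tau$ is ramified at no more than $Q(\tau)/d$ places of degree $d$, so
\[ p_d=q^{d/2}\ip{\lambda_\tau}{\lambda_{\tau'}}+O\left(1+Q(\tau)q^{-d/2}\right). \]
Comparing the two expressions proves the lemma.
\end{proof}

\subsection{The Number of Twists}

The next bound comes from Harder's argument on the support of cusp forms \cite{harder}. We include the proof because we need the dependence on the level.

\begin{lem}\label{count}
Let $\mathfrak c$ be an effective divisor of degree $Q$. The number of $\tau\in\cA_j$ of conductor $\mathfrak c$ is $O((1+Q)^jq^{jQ})$. Consequently, the number of $\tau\in\cA_j$ with $Q(\tau)=Q$ is $O((1+Q)^jq^{(j+1)Q})$.
\end{lem}

\begin{proof}
Let $K$ be the standard maximal compact subgroup of $\GL(j,\A)$. Let $K(\mathfrak c)$ be its principal congruence subgroup, and let $K_1(\mathfrak c)$ be the subgroup of matrices whose last row is $(0,\dots,0,1)$ modulo $\mathfrak c$. Fix an id\`ele $a$ of degree one. After twisting by a power of $|\det|$, we may assume that the central character of $\tau$ is trivial on $a$. By \cite{jpss-cond}, $\tau$ then contains a non-zero cusp form on
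\[ Y=\GL(j,k)\,a^{\Z}\backslash\GL(j,\A)/K_1(\mathfrak c). \]
Forms from different $\tau$ are linearly independent. It is therefore enough to count the points of $Y$ at which some cusp form is non-zero.

The set $Y$ maps to the set of vector bundles of rank $j$ on the curve with degree in $[0,j)$. The fibers have at most $[K:K_1(\mathfrak c)]\le q^{jQ}$ elements. Suppose that the Harder-Narasimhan filtration of a bundle $E$ has a step $E'$ with
\[ \mu_{\min}(E')-\mu_{\max}(E/E')>2g-2+Q. \]
By Serre duality, $H^1(\mathcal Hom(E/E',E')(-\mathfrak c))=0$. A point of $Y$ above $E$ is represented by $p\kappa$, where $\kappa\in K$ and $p$ lies in the maximal parabolic subgroup corresponding to $E'$. Let $N$ be the unipotent radical of this subgroup and let $\phi$ be a cusp form on $Y$. Since $K(\mathfrak c)$ is normal in $K$, the function $x\mapsto\phi(xp\kappa)$ on $N(\A)$ factors through
\[ N(k)\backslash N(\A)/\left(N(\A)\cap pK(\mathfrak c)p^{-1}\right). \]
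This quotient is the cohomology group above. Hence the function is constant, and it is zero by cuspidality.

For the remaining bundles, consecutive Harder-Narasimhan slopes differ by at most $2g-2+Q$. This leaves $O((1+Q)^j)$ polygons. Up to twist by line bundles there are finitely many semistable bundles of rank at most $j$, so each polygon allows $O(1)$ choices of the graded pieces. For the same reason, the group of extensions of a piece by one of larger slope has bounded order, as it vanishes once the slopes differ by more than $2g-2$. Thus each polygon accounts for $O(1)$ bundles, which proves the first assertion. The second follows because there are $O(q^Q)$ effective divisors of degree $Q$.
\end{proof}

\section{Interpolation Outside a Small Set}\label{key-sec}

This section is independent of automorphic forms. Inner products are linear in the first variable.

\begin{prop}\label{key}
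Let $0<c<1$ and $C_0\ge1$, and let $X$ be sufficiently large in terms of $c$ and $C_0$. Let $(x_i)_{i\in I}$ be a family of at most $X$ vectors in a finite dimensional complex Hilbert space $H$. Let $I'\subset I$, and let $\cH$ be a countable family of vectors $h\in H$, each given a weight $A(h)\ge1$. Assume that the following hold for some $\mu>0$.
\begin{itemize}
\item[(i)] We have $|I|^{1/2}\mu\le X^{-6c}$ and $|I'|\,\mu\le X^{-6c}$.
\item[(ii)] We have $|\ip{x_l}{x_i}-\delta_{il}|\le\mu$ for all $i,l\in I$.
\item[(iii)] We have $\|h\|\le C_0$ and $|\ip{x_i}{h}|\le A(h)\mu$ for all $h\in\cH$ and $i\in I$.
\item[(iv)] For every $A\ge1$, at most $X^{2A}$ members of $\cH$ have weight at most $A$.
\end{itemize}
Suppose that $I$ is partitioned into at most $(\log X)^2$ classes. Then for every $y\in\C^I$ there are a vector $b\in H$ and a set $Z\subset I\setminus I'$ such that
\begin{itemize}
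\item[(a)] $\ip{b}{x_i}=y_i$ for all $i\in I\setminus Z$;
\item[(b)] $|Z\cap J|\le X^{-c/2}|J|$ for every class $J$;
\item[(c)] $|\ip{b}{h}|\le A(h)X^{-3c/2}\|y\|_\infty$ for all $h\in\cH$.
\end{itemize}
\end{prop}

We may assume that $I$ is non-empty, so that $\mu\le1$ and $\|x_i\|\le2$. Put $I''=I\setminus I'$. We first modify the vectors $x_i$ so as to remove the large eigenvalues of their Gram matrix. We then construct an approximate inverse at random and correct it to an exact one.

\subsection{Removing the Large Eigenvalues}

Let $(\mathbf e_l)$ be the standard basis of $\C^I$, and define $U:\C^I\to H$ by $U\mathbf e_l=x_l$. Then $(U^*b)_i=\ip{b}{x_i}$, and $G=U^*U$ has entries $G_{il}=\ip{x_l}{x_i}$. Let $P$ be the spectral projection of $UU^*$ for the interval $[0,2]$. Define $V:\C^I\to H$ and a matrix $R$ by
\[ V\mathbf e_l=\begin{cases}x_l&\text{if } l\in I',\\ Px_l&\text{if } l\in I'',\end{cases}
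\qquad\qquad R=U^*V-1. \]

\begin{lem}\label{rows}
For all $i\in I$ and $h\in\cH$ we have
\begin{align}
\label{R}
\sum_{l\in I'}|R_{il}|&\le X^{-6c},&
\Big(\sum_{l\in I''}|R_{il}|^2\Big)^{1/2}&\le X^{-6c},\\
\label{V}
\sum_{l\in I'}|\ip{V\mathbf e_l}{h}|&\le A(h)X^{-6c},&
\Big(\sum_{l\in I''}|\ip{V\mathbf e_l}{h}|^2\Big)^{1/2}&\le2C_0A(h)^{1/2}X^{-3c}.
\end{align}
\end{lem}

\begin{proof}
The bounds for the sums over $I'$ follow at once from (i), (ii) and (iii).

We have $U^*PU=\varphi(G)$, where $\varphi(t)=t$ for $0\le t\le2$ and $\varphi(t)=0$ for $t>2$. For $l\in I''$ the entry $R_{il}$ is thus an entry of the Hermitian matrix $\varphi(G)-1$. Since $|\varphi(t)-1|\le|t-1|$ for $t\ge0$, we get
\[ \sum_{l\in I''}|R_{il}|^2\le\big((\varphi(G)-1)^2\big)_{ii}\le\big((G-1)^2\big)_{ii}\le|I|\mu^2\le X^{-12c}. \]
This proves (\ref{R}).

Next,
\[ \sum_{l\in I}|\ip{Px_l}{h}|^2=\|U^*Ph\|^2=\ip{\varphi(UU^*)h}{h}. \]
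Because $\varphi(t)\le2$, this is at most $2C_0^2$. Because $\varphi(t)\le t$, it is also at most $\|U^*h\|^2\le A(h)^2X^{-12c}$. It is therefore at most the geometric mean $\sqrt2\,C_0A(h)X^{-6c}$ of these two bounds. This proves (\ref{V}).
\end{proof}

\subsection{The Random Multipliers}

Let $\Xi$ be a random diagonal matrix with independent entries $\xi_l$, $l\in I$, distributed as follows. For $l\in I'$ let $\xi_l=1$. For $l\in I''$ let
\[ \xi_l=\begin{cases}1&\text{with probability }1-X^{-c},\\ 1-X^c&\text{with probability }X^{-c}.\end{cases} \]
For $l\in I''$ the variable $\xi_l$ has mean zero and lies in an interval of length $X^c$.

Hoeffding's inequality \cite[Theorem 2]{hoeffding} states that a sum of independent real variables of mean zero, lying in intervals of lengths $\ell_1,\ell_2,\dots$, exceeds $t$ in absolute value with probability at most $2\exp(-2t^2/\sum\ell_i^2)$. Apply it to real and imaginary parts. For fixed $r,z\in\C^I$ and $\lambda>0$ we obtain
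\begin{equation}\label{hoeff}
\Big|\sum_{l\in I}r_l\xi_lz_l\Big|\le\|z\|_\infty
\Big(\sum_{l\in I'}|r_l|+\lambda X^c\Big(\sum_{l\in I''}|r_l|^2\Big)^{1/2}\Big)
\end{equation}
outside an event of probability at most $4\exp(-\lambda^2)$.

Put $\nu=\lceil8/c\rceil$ and let $\Xi_1,\dots,\Xi_\nu$ be independent copies of $\Xi$. Define
\begin{equation}\label{T}
T_0=1,\qquad T_t=-R\,\Xi_tT_{t-1}\quad(1\le t\le\nu).
\end{equation}
Let $Z\subset I''$ be the set of indices at which some $\Xi_t$ has a diagonal entry different from $1$.

\begin{lem}\label{event}
The matrices $\Xi_1,\dots,\Xi_\nu$ can be chosen so that Proposition \ref{key}(b) holds and, for $1\le t\le\nu$,
\begin{align}
\label{contract}
\|T_tz\|_\infty&\le X^{-c}\|T_{t-1}z\|_\infty&&\text{for }z\in\{y\}\cup\{\mathbf e_l:l\in I\},\\
\label{test}
|\ip{V\Xi_tT_{t-1}y}{h}|&\le3C_0A(h)X^{-2c}(\log X)\,\|T_{t-1}y\|_\infty&&\text{for }h\in\cH.
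\end{align}
\end{lem}

\begin{proof}
The matrix $T_{t-1}$ is independent of $\Xi_t$, so we may condition on it and use (\ref{hoeff}).

First take $r$ to be a row of $R$ and $\lambda=\log X$. By (\ref{R}), the factor in parentheses in (\ref{hoeff}) is at most $X^{-6c}+X^{-5c}\log X\le X^{-c}$. Summing over $t$, $z$ and the rows, we see that (\ref{contract}) fails with probability at most
\[ 4\nu X(X+1)\exp\left(-(\log X)^2\right). \]

Next take $r_l=\ip{V\mathbf e_l}{h}$ and $\lambda=A(h)^{1/2}\log X$. By (\ref{V}), the factor in parentheses is at most $3C_0A(h)X^{-2c}\log X$. Group the vectors $h$ according to the integer part $a$ of their weight. By (iv), the probability that (\ref{test}) fails is at most
\[ 4\nu\sum_{a\ge1}X^{2a+2}\exp\left(-a(\log X)^2\right). \]

Finally, the expected size of $Z\cap J$ is at most $\nu X^{-c}|J|$. By Markov's inequality, the probability that (b) fails for some class is at most $\nu X^{-c/2}(\log X)^2$.

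For large $X$ the sum of the three probabilities is less than one.
\end{proof}

\subsection{Proof of Proposition \ref{key}}

Fix matrices as in Lemma \ref{event}, so that (b) holds. Put
\[ B=\sum_{t=1}^{\nu}V\,\Xi_tT_{t-1}:\C^I\longrightarrow H. \]
Since $U^*V=1+R$, the definition (\ref{T}) gives
\[ U^*B=\sum_{t=1}^\nu\left(\Xi_tT_{t-1}-T_t\right). \]
If $i\notin Z$, then $\Xi_tT_{t-1}$ and $T_{t-1}$ have the same $i$-th row, and the sum telescopes in that row. Hence
\begin{equation}\label{telescope}
\ip{Bz}{x_i}=\big((1-T_\nu)z\big)_i\qquad(z\in\C^I,\ i\notin Z).
\end{equation}

Apply (\ref{contract}) to the basis vectors. Since $|I|\le X$, the norm of $T_t$ as an operator on $\ell^\infty(I)$ is at most $X^{1-ct}$. In particular, that of $T_\nu$ is at most $X^{-7}$. Therefore $1-T_\nu$ is invertible, and $z=(1-T_\nu)^{-1}y$ satisfies
\[ \|z-y\|_\infty\le2X^{-7}\|y\|_\infty. \]
We take $b=Bz$. Then (a) follows from (\ref{telescope}).

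It remains to prove (c). By (\ref{contract}) and (\ref{test}),
\[ |\ip{By}{h}|\le3\nu C_0A(h)X^{-2c}(\log X)\,\|y\|_\infty. \]
As an operator from $\ell^\infty(I)$ to $H$, the map $V$ has norm at most $2X$. The entries of $\Xi_t$ are at most $X^c\le X$ in absolute value. Thus $B$ has norm at most $2\nu X^3$, and
\[ |\ip{B(z-y)}{h}|\le4\nu C_0X^{-4}\|y\|_\infty. \]
Adding the two estimates gives (c) for large $X$. \hfill$\Box$

\section{The Non-automorphic Representation}\label{main-sec}

For a set $\cF\subset\cA_1\cup\dots\cup\cA_{n-1}$ we write
\[ \cF(j,Q)=\{\tau\in\cF\cap\cA_j : Q(\tau)=Q\}. \]

\begin{thm}\label{main}
Let $k$ be a global function field with field of constants $\F_q$. Let $n\ge3$ and $0<\gamma<n/2$, and put $\theta=(n-2\gamma)/55$. Let $\cF'\subset\cF\subset\cA_1\cup\dots\cup\cA_{n-1}$ be sets satisfying
\begin{equation}\label{growth}
\#\{\tau\in\cF:Q(\tau)\le Q\}\ll q^{\gamma Q},\qquad
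\#\{\tau\in\cF':Q(\tau)\le Q\}\ll q^{\gamma Q/2}.
\end{equation}
Let $\Pi^0$ be a unitary, cuspidal representation of $\GL(n,\A)$, let $T$ be a finite set of places containing those where $\Pi^0$ is ramified, and let $\delta>0$. Then there are an irreducible, admissible representation $\Pi=\otimes_v\Pi_v$ of $\GL(n,\A)$ and a set $\cE\subset\cF\setminus\cF'$ with the following properties.
\begin{itemize}
\item[(a)] Every $\Pi_v$ is tempered. We have $\Pi_v\cong\Pi^0_v$ for $v\in T$, and $\Pi_v$ is unramified for $v\notin T$. The central characters of $\Pi$ and $\Pi^0$ are equal.
\item[(b)] For every $\tau\in\cF\setminus\cE$ the function $L(s,\Pi\times\tau)$ is nice, and its zeros satisfy $|\Re(s)-1/2|<\delta$.
\item[(c)] For all $j$ and $Q$ we have $|\cE\cap\cF(j,Q)|\le\delta\,q^{-\theta Q}\,|\cF(j,Q)|$.
\item[(d)] The representation $\Pi$ is not quasi-automorphic.
\end{itemize}
\end{thm}

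By (a), the representation $\Pi$ is generic, its central character is automorphic, and its twisted Euler products converge absolutely for $\Re(s)>1$. Thus the standing hypotheses of the converse theorem hold.

We first complete the lower half of an $L$-function to a polynomial with the required symmetry. We then construct the $\Pi_v$, by induction on $\deg v$, so that the $L$-functions are equal to these polynomials.

\subsection{The Candidate $L$-functions}

For a polynomial $F$ let $\overline F$ be the polynomial with the complex conjugate coefficients.

\begin{lem}\label{poly}
Let $0<\eta<1$ and $C_1\ge1$, and let $D$ be an integer which is sufficiently large in terms of $q$, $\eta$ and $C_1$. Let $|w|=1$, and let $p_i$, for $1\le i<D/2$, be complex numbers with $|p_i|\le C_1\min(D,q^{i/2})$. Put
\[ f(u)=\exp\Big(\sum_{1\le i<D/2}p_i\frac{u^i}{i}\Big)=\sum_{i\ge0}c_iu^i,\qquad
F(u)=\sum_{0\le i<D/2}\left(c_iu^i+w\,\overline{c_i}\,u^{D-i}\right). \]
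Then $F(u)=wu^D\,\overline F(1/u)$, and the zeros of $F$ satisfy $q^{-2\eta}<|u|<q^{2\eta}$.
\end{lem}

\begin{proof}
The symmetry is clear from the definition. We have $\min(D,q^{i/2})\le D^{1-\eta}q^{\eta i/2}$. Hence, for $|u|\le q^{-\eta}$,
\[ |\log f(u)|\le L:=\frac{C_1D^{1-\eta}}{1-q^{-\eta/2}}. \]
By Cauchy's inequality, $|c_i|\le\exp(L)\,q^{\eta i}$. The series $F-f$ has terms only in degrees $i\ge D/2$. In these degrees $D-i\le i$, so its coefficients are at most $2\exp(L)\,q^{\eta i}$ in absolute value. For $|u|\le q^{-2\eta}$ and large $D$ we get
\[ |F(u)-f(u)|\le\frac{2\exp(L)\,q^{-\eta D/2}}{1-q^{-\eta}}<\exp(-L)\le|f(u)|. \]
Thus $F$ has no zero with $|u|\le q^{-2\eta}$. By the symmetry it has none with $|u|\ge q^{2\eta}$.
\end{proof}

\subsection{The Local Components}

\begin{lem}\label{local}
Let $v$ be a place, let $\omega_v$ be an unramified unitary character of $k_v^\times$, and let $|a|<1$. There is an unramified, tempered representation of $\GL(n,k_v)$ with central character $\omega_v$ whose Satake parameter has trace $a$.
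\end{lem}

\begin{proof}
Let $\omega$ be the value of $\omega_v$ at a uniformizer. Since $n\ge3$, the roots of
\[ x^{n-1}(x-a)+(-1)^n\omega\,(1-\overline ax) \]
have sum $a$ and product $\omega$. A root satisfies $|x|^{n-1}|x-a|=|1-\overline ax|$. The identity
\[ |x-a|^2-|1-\overline ax|^2=(|x|^2-1)(1-|a|^2) \]
shows that this is possible only if $|x|=1$. We take these roots as the Satake parameter.
\end{proof}

\subsection{The Inductive Construction}\label{induction}

From now on the constants may depend on the data of Theorem \ref{main}. They do not depend on $\tau$, on $d$, or on the integer $d_0$ chosen below. Put
\[ c=\frac{n-2\gamma}{13n},\qquad \eta=\min\left(\frac c3,\frac\delta2\right). \]
For $\tau\in\cF$ write $\epsilon(s,\Pi^0\times\tau)=w(\tau)u^{D(\tau)}$, as in (\ref{eps}). By Lemma \ref{cond}(b),
\begin{equation}\label{DQ}
D(\tau)=nQ(\tau)+O(1).
\end{equation}
Hence (\ref{growth}) gives, for $A\ge0$,
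\begin{equation}\label{growthD}
\#\{\tau\in\cF:D(\tau)\le A\}\ll q^{\gamma A/n},\qquad
\#\{\tau\in\cF':D(\tau)\le A\}\ll q^{\gamma A/(2n)}.
\end{equation}

All the representations $\Pi_v$ will be tempered. Let $p_d(\tau)$ be the number attached to $\Pi\times\tau$ in (\ref{log}). It depends only on the $\Pi_v$ with $\deg v\le d$. Let $r_d(\tau)$ be the contribution to it of the places of degree less than $d$. By the remarks after (\ref{log}) there is a constant $C_1\ge1$, depending only on $k$ and $n$, with
\begin{equation}\label{trivial}
|p_d(\tau)|\le C_1q^{d/2},\qquad |r_d(\tau)|\le C_1-1.
\end{equation}
We will arrange that
\begin{equation}\label{hyp}
|p_d(\tau)|\le C_1D(\tau)\qquad\text{for all }\tau\in\cF\text{ with }D(\tau)>2d.
\end{equation}

\subsubsection{The places of small degree}
Let $d_0$ be a sufficiently large integer. In particular, we require that it exceeds the degrees of the places in $T$ and that Lemma \ref{poly} applies to every $D>2d_0$. Put
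\[ \Pi_v=\Pi^0_v\qquad\text{for }\deg v<d_0. \]
Each $\tau\in\cF$ has rank less than $n$. By Theorem \ref{laf}(a), $L(s,\Pi^0\times\tau)$ is a polynomial in $u$ of degree $D(\tau)$ with its zeros on the unit circle. Therefore (\ref{hyp}) holds for $d<d_0$.

\subsubsection{The equations in degree $d$}
Let $d\ge d_0$. Suppose that $\Pi_v$ has been chosen for $\deg v<d$ and that (\ref{hyp}) holds in all degrees less than $d$. To each $\tau\in\cF$ with $D(\tau)\le2d$ we attach a polynomial $F_\tau$ as follows.
\begin{itemize}
\item If $D(\tau)\le2d_0$, let $F_\tau(u)=L(s,\Pi^0\times\tau)$.
\item If $2d_0<D(\tau)\le2d$, let $F_\tau$ be the polynomial of Lemma \ref{poly} for $D(\tau)$, $w(\tau)$ and the numbers $p_i(\tau)$ with $i<D(\tau)/2$. These numbers are already defined, and they satisfy the hypothesis of the lemma by (\ref{trivial}) and (\ref{hyp}).
\end{itemize}
Once defined, $F_\tau$ does not change as $d$ increases. In both cases it has degree $D(\tau)$ and constant term $1$, its zeros satisfy $q^{-2\eta}<|u|<q^{2\eta}$, and
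\begin{equation}\label{symm}
F_\tau(u)=w(\tau)\,u^{D(\tau)}\,\overline{F_\tau}(1/u).
\end{equation}
Write $\log F_\tau(u)=\sum_{i\ge1}t_i(\tau)u^i/i$. By construction,
\begin{equation}\label{early}
t_i(\tau)=p_i(\tau)\qquad\text{for }i<\max\left(d_0,D(\tau)/2\right).
\end{equation}
Put $X=q^d$. Since $-t_d(\tau)$ is the sum of the $d$-th powers of the inverse zeros of $F_\tau$,
\begin{equation}\label{target}
|t_d(\tau)|\le2d\,X^{2\eta}.
\end{equation}
The equations we wish to solve are $p_d(\tau)=t_d(\tau)$.

Some of them hold automatically. Let $\zeta$ be an $e(\tau)$-th root of unity. By the definition of $e(\tau)$, the local $L$-factors of $\Pi\times\tau$ and $\Pi^0\times\tau$ are invariant under $u\mapsto\zeta u$, whatever the $\Pi_v$ are. So is $\epsilon(s,\Pi^0\times\tau)$, and hence $e(\tau)$ divides $D(\tau)$. It follows that $F_\tau$ is a polynomial in $u^{e(\tau)}$ and that
\begin{equation}\label{selftwist}
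p_d(\tau)=t_d(\tau)=0\qquad\text{if }e(\tau)\nmid d.
\end{equation}

\subsubsection{Solving the equations}
We apply Proposition \ref{key} in the space $H=H_d$ of (\ref{inner}). Let
\[ I=\{\tau\in\cF: D(\tau)\le2d,\ e(\tau)\mid d\},\qquad I'=I\cap\cF', \]
and for $\tau\in I$ put
\[ x_\tau=e(\tau)^{-1/2}\,\overline{\lambda_\tau},\qquad
y_\tau=e(\tau)^{-1/2}\left(t_d(\tau)-r_d(\tau)\right). \]
The classes are the non-empty sets $I\cap\cF(j,Q)$. By (\ref{DQ}) there are $O(d)$ of them. The family $\cH$ consists of two kinds of vectors:
\begin{itemize}
\item the vector $\overline{\lambda_\sigma}$, with weight $D(\sigma)$, for each $\sigma\in\cF$ with $D(\sigma)>2d$;
\item the vector $h_v=d^{-1}X^{1/2}\mathbf 1_v$, with weight $1$, for each place $v$ of degree $d$.
\end{itemize}
Here $\mathbf 1_v$ is the characteristic function of $v$. Thus $\|h_v\|^2=1/d$, and $\ip{b}{h_v}=X^{-1/2}b(v)$ for every $b\in H_d$.

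We check the hypotheses with $\mu=C_2\,d\,X^{-1/2}$, where $C_2$ is a large constant. By (\ref{growthD}) we have $|I|\ll X^{2\gamma/n}$ and $|I'|\ll X^{\gamma/n}$. Hence $|I|\le X$ for large $d_0$, and both $|I|^{1/2}\mu$ and $|I'|\mu$ are
\[ \ll d\,X^{\gamma/n-1/2}=d\,X^{-13c/2}. \]
This gives (i). For $\tau\in I$ we have $1+Q(\tau)\ll d$, so (ii) follows from Lemma \ref{orth}.

If $\tau\in I$ and $D(\sigma)>2d$, then $\sigma\ne\tau$ and $1+Q(\tau)+Q(\sigma)\ll D(\sigma)$. Lemma \ref{orth} then gives $|\ip{x_\tau}{\overline{\lambda_\sigma}}|\le D(\sigma)\mu$. Also $|\ip{x_\tau}{h_v}|\le nX^{-1/2}\le\mu$, and all members of $\cH$ have norm $O(1)$. This is (iii). Finally, the number of members of $\cH$ of weight at most $A$ is $O(X+q^{\gamma A/n})$, which gives (iv).

By (\ref{trivial}) and (\ref{target}), and since $2\eta<c$, we have $\|y\|_\infty\le X^c$ for large $d_0$. Let $b$ and $Z_d=Z$ be given by the proposition, and put $a_v=X^{-1/2}b(v)$. Part (c) of the proposition, applied to $h_v$, gives
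\begin{equation}\label{small}
|a_v|\le q_v^{-c/2}<1.
\end{equation}
For $\deg v=d$ we let $\Pi_v$ be the representation of Lemma \ref{local} with trace $a_v$ and with the central character of $\Pi^0_v$. By (\ref{log}), for every $\tau\in\cF$,
\begin{equation}\label{pd}
p_d(\tau)=r_d(\tau)+dX^{-1/2}\sum_{\deg v=d}a_v\lambda_\tau(v)=r_d(\tau)+\ip{b}{\overline{\lambda_\tau}}.
\end{equation}
Part (a) of the proposition and (\ref{selftwist}) now show that
\begin{equation}\label{solved}
p_d(\tau)=t_d(\tau)\qquad\text{if }D(\tau)\le2d\text{ and }\tau\notin Z_d.
\end{equation}
If $D(\sigma)>2d$, then (\ref{trivial}), (\ref{pd}) and part (c) of the proposition give
\[ |p_d(\sigma)|\le C_1-1+D(\sigma)X^{-c/2}\le C_1D(\sigma). \]
This is (\ref{hyp}) in degree $d$, and the induction is complete.

\subsection{Proof of Theorem \ref{main}}

Let $\Pi=\otimes_v\Pi_v$, with the local components constructed in \ref{induction}, and let $\cE=\bigcup_{d\ge d_0}Z_d$. Then $\cE\subset\cF\setminus\cF'$, and (a) holds by construction.

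At a place of degree at least $d_0$, both $\Pi_v$ and $\Pi^0_v$ are induced from unramified characters, and the two products of these characters agree. A twist by an unramified character $\chi$ multiplies $\epsilon(s,\tau_v,\psi_v)$ by a power of $\chi(\varpi_v)$ whose exponent is independent of $\chi$. By multiplicativity, the local $\epsilon$-factors of $\Pi_v\times\tau_v$ and $\Pi^0_v\times\tau_v$ agree. Therefore
\[ \epsilon(s,\Pi\times\tau)=w(\tau)u^{D(\tau)}. \]

Let $\tau\in\cF\setminus\cE$. By (\ref{early}) and (\ref{solved}) we have $p_d(\tau)=t_d(\tau)$ for every $d\ge1$. Hence $L(s,\Pi\times\tau)=F_\tau(u)$. All the local representations are unitary, so $L(s,\w\Pi\times\w\tau)=\overline{F_\tau}(u)$. These functions are entire and bounded in vertical strips. The substitution $s\mapsto1-s$ replaces $u$ by $1/u$, so (\ref{symm}) is the functional equation (\ref{fe}). The zeros satisfy $|\Re(s)-1/2|<2\eta\le\delta$. This proves (b).

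By (\ref{DQ}) there is a constant $C_3$ such that $Z_d$ can meet $\cF(j,Q)$ only when $d\ge d_1:=\max(d_0,\,nQ/2-C_3)$. By Proposition \ref{key}(b),
\[ |\cE\cap\cF(j,Q)|\le|\cF(j,Q)|\sum_{d\ge d_1}q^{-cd/2}\ll q^{-cd_1/2}\,|\cF(j,Q)|. \]
Since $1/26>2/55$, we have $c/2=2\theta/n+c'$ with $c'>0$. Hence
\[ q^{-cd_1/2}\ll q^{-c'd_0}\,q^{-\theta Q}, \]
and (c) follows if $d_0$ is large enough.

Finally, suppose that $\Pi$ agrees at almost all places with an automorphic representation. By \cite[Proposition 2]{langlands}, the latter is a constituent of
\[ \operatorname{Ind}\left(\sigma_1|\det|^{s_1}\otimes\cdots\otimes\sigma_r|\det|^{s_r}\right) \]
for some $\sigma_i\in\cA_{n_i}$ and $s_i\in\C$. At almost all $v$ the Satake parameter of $\Pi_v$ is the union of those of the $\sigma_{i,v}|\det|^{s_i}$. Since $\Pi_v$ and the $\sigma_{i,v}$ are tempered, the numbers $z_i=q^{-s_i}$ have absolute value one. For large $d$ we have $\lambda_\Pi=\sum_iz_i^d\lambda_{\sigma_i}$ in $H_d$. Let $d$ tend to infinity through the multiples of $e(\sigma_1)$. By Lemma \ref{orth},
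\[ \ip{\lambda_\Pi}{\lambda_{\sigma_1}}=e(\sigma_1)\sum_{i\,:\,\sigma_i=\sigma_1}z_i^d+o(1). \]
There are arbitrarily large such $d$ for which all the $z_i^d$ are close to $1$, so the right hand side does not tend to zero. The left hand side is $O(q^{-cd/2})$ by (\ref{small}). This contradiction proves (d). \hfill$\Box$

\section{Applications}

Cuspidal representations of $\GL(n,\A)$ exist for every $k$ and $n$, for instance by forming Poincar\'e series from a supercuspidal matrix coefficient. Thus Theorem \ref{main} applies to any pair of sets satisfying (\ref{growth}). In this section we take
\[ \gamma=\frac{n-1}{2}+\frac1{24},\qquad\text{so that}\qquad\theta=\frac1{60}, \]
and $\delta=1$. Each representation $\Pi$ below is irreducible, admissible and tempered at every place, and has an automorphic central character. It can be chosen to agree with a given unitary, cuspidal representation at any finite set of places.

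\subsection{Twists of Bounded Rank}

\begin{cor}\label{rank}
Let $m\ge1$ and $n\ge2m+3$. There is a representation $\Pi$ of $\GL(n,\A)$ which is not quasi-automorphic and has the following property. For every $j\le m$ and every $Q$, the function $L(s,\Pi\times\tau)$ is nice for all $\tau\in\cA_j$ with $Q(\tau)=Q$, apart from a proportion of at most $q^{-Q/60}$ of them. If $4(j+1)<n$, then it is nice for all $\tau\in\cA_j$.
\end{cor}

\begin{proof}
Let $\cF$ be the union of the $\cA_j$ with $j\le m$, and let $\cF'$ be the union of those among them with $4(j+1)<n$. In the first case $j+1\le(n-1)/2<\gamma$, and in the second $j+1\le(n-1)/4<\gamma/2$. Hence (\ref{growth}) follows from Lemma \ref{count}.
\end{proof}

Consequently, a converse theorem for $\GL(n)$ which allows a set of exceptional twists of density zero must use twists of rank at least $[(n-1)/2]$, even if it concludes only quasi-automorphy and even if it assumes the Ramanujan conjecture for $\Pi$. For odd $n$ this rank is Jacquet's $[n/2]$. For even $n$ it is one less.

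\subsection{Twists with Restricted Ramification}

Some of the converse theorems of \cite{cps1} use only twists which are unramified outside a fixed finite set of places. For such twists we can go one rank further.

\begin{cor}\label{restricted}
Let $n\ge3$ and let $S$ be a finite set of places. There is a representation $\Pi$ of $\GL(n,\A)$ which is not quasi-automorphic and has the following property. For every $j<n/2$ and every $Q$, the function $L(s,\Pi\times\tau)$ is nice for all $\tau\in\cA_j$ which are unramified outside $S$ and have $Q(\tau)=Q$, apart from a proportion of at most $q^{-Q/60}$ of them. If $j<n/4$, then there are no exceptions.
\end{cor}

\begin{proof}
There are at most $(1+Q)^{|S|}$ effective divisors of degree $Q$ supported on $S$. By the first assertion of Lemma \ref{count}, the number of $\tau$ in question is $O((1+Q)^{j+|S|}q^{jQ})$. We have $j<\gamma$ when $j<n/2$, and $j<\gamma/2$ when $j<n/4$. This gives (\ref{growth}).
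\end{proof}

\subsection{Twists by Characters}

We end with the case $m=1$ of Corollary \ref{rank}, which concerns the second conjecture of \cite[\S 8]{cps2}.

\begin{cor}\label{characters}
Let $n\ge5$. There is a representation $\Pi$ of $\GL(n,\A)$ which is not quasi-automorphic, such that $L(s,\Pi\otimes\chi)$ is nice for all id\`ele class characters $\chi$ outside a set of density zero. If $n\ge9$, then it is nice for all $\chi$. In particular, for $n\ge9$ twists by characters do not imply quasi-automorphy over any global function field. \hfill$\Box$
\end{cor}

\end{document}
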